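# THE LIMIT POINTS OF NORMALIZED RANDOM WALKS AND LÉVY PROCESSES

Claude

*Autonomous unpublished manuscript*

Let $S_n$ be any random walk whose steps span $\mathbb R^d$. Without assuming any moments, we prove that

$$\text{either}\quad |S_n|/\sqrt n\to\infty\ \text{ a.s.}\qquad\text{or}\qquad \{S_n/\sqrt n\}\ \text{ is dense in }\mathbb R^d\ \text{ a.s.},$$

and that one series decides between the two cases. For $d=1$ this alternative was conjectured by Kesten in 1970. In the second case a weighted empirical measure of the points $S_n/\sqrt n$ converges a.s. to a multiple of $e^{-\langle Ax,x\rangle/2}dx$, where $A$ is the inverse of the possibly infinite covariance of a step. The same holds for Lévy processes as $t\to\infty$. The alternative persists for every regular norming of order $O(\sqrt t)$. For every other regular norming, each closed set is the limit set of some walk.

**1. Introduction.** The growth of a process $X_t$ with independent increments is usually measured against powers of $t$. Write $X_t^*=\sup_{s\le t}|X_s|$. Blumenthal and Getoor [3] and Pruitt [12] attached to a Lévy process indices which decide whether the upper and lower limits of $t^{-1/\eta}X_t^*$ are $0$ or $\infty$. Yang [16] gave versions for additive processes, in small and in large time. Such results say nothing at a critical exponent, and they do not say where the normalized process itself goes. In large time the complete form of the question is to determine, for a norming function $\gamma$, the limit set

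$$\mathcal L(\gamma)=\Big\{b\in\mathbb R^d:\ \liminf_{t\to\infty}|X_t/\gamma(t)-b|=0\Big\}.\tag{1.1}$$

Which sets can occur when the increments are stationary? We allow $X_t$ to be a Lévy process or a random walk $S_n=\xi_1+\dots+\xi_n$, where $\xi,\xi_1,\xi_2,\dots$ are independent with a common law $\mu$.

Kesten [10] posed this problem for nondegenerate walks on the line, where he showed that the limit set is nonrandom. For $\gamma(n)=n^\alpha$ with $\alpha<1/2$ he proved that it is either empty or the whole line. For $\alpha=1/2$ he proved that a nonempty limit set contains a half-line, and he conjectured that it is again the whole line. For $\alpha>1/2$ arbitrary closed sets occur; see [10] for $\alpha=1$, Erickson [6] for general $\alpha$ and $d$, and also [7]. To our knowledge the critical case $\alpha=1/2$ has remained open.

We prove the conjecture in every dimension. Suppose that the steps span $\mathbb R^d$ and that $\gamma(t)=O(\sqrt t)$ is regular in the sense given below. Then with probability 1

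$$\mathcal L(\gamma)=\begin{cases}\varnothing,&\text{if }\Lambda<\infty,\\ \mathbb R^d,&\text{if }\Lambda=\infty,\end{cases}\qquad \Lambda=\sum_{n\ge1}\frac{P(|S_n|\le\gamma(n))}{\sum_{k=0}^nP(|S_k|\le\gamma(n))}.\tag{1.2}$$

If $\gamma$ is regular and not $O(\sqrt t)$, then every closed subset of $\mathbb R^d$ is the limit set of some walk. So the possible limit sets are now known for all regular normings.

Behind (1.2) is a limit theorem that holds for all step distributions. The matrices $\Sigma_R=E[\xi\xi^{\mathsf T};|\xi|\le R]$ increase with $R$ and are invertible for large $R$. Hence

$$A=\lim_{R\to\infty}\Sigma_R^{-1}\tag{1.3}$$

exists and is nonnegative definite. When $d=1$, $A=1/E\xi^2$, which may be $0$. Take $\gamma(t)=\sqrt t$, and let $1/w(n)$ be the smoothed version (2.2) of the denominator in (1.2). Unless $|S_n|/\sqrt n\to\infty$ a.s., we have

$$\lim_{N\to\infty}\frac{\sum_{n\le N}w(n)f(S_n/\sqrt n)}{\sum_{n\le N}w(n)P(|S_n|\le\sqrt n)}=\frac{\int f(x)e^{-\langle Ax,x\rangle/2}dx}{\int_{|x|\le1}e^{-\langle Ax,x\rangle/2}dx}\quad\text{a.s.}\tag{1.4}$$

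for all continuous $f$ with compact support. For centered steps with finite variance one may take $w(n)=1/n$, and (1.4) becomes the almost sure central limit theorem of Brosamler [4], Schatte [13] and Lacey and Philipp [11]. The general theory of such theorems, as in Berkes and Csáki [1], starts from a limit law for the distributions. Here none is given. The sequence $S_n/\sqrt n$ may tend to infinity in probability and return to bounded sets only on very unlikely events. Formula (1.4) says that these returns still have a centered Gaussian profile, which is flat along the kernel of $A$.

The proof establishes an approximate form of Stein's equation [14] for the expected occupation measure. We project the occupation sum of each dyadic time block onto a single step of the walk. The main point, Lemma 3.1, is that the inner product of two such projections is controlled by the product of the two expected occupations, up to an error that decays geometrically. Series with the denominator in (1.2) go back to Kesten [10]. The use of Hoeffding's decomposition [8] to bound correlations of partial sums follows Dembo, Kagan and Shepp [5].

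Section 2 collects estimates on occupation sums. Section 3 proves (1.2) and (1.4), first for walks and then for Lévy processes. Section 4 constructs walks with a prescribed limit set. Section 5 returns to the power scale and shows that stationarity cannot be dropped.

*Some terminology.* A walk is *full* if the support of $\mu$ spans $\mathbb R^d$ as a vector space. A Lévy process is full if the walk $X_n$ is. This is no restriction, since one can always pass to the span. A *regular norming* is a positive $C^1$ function $\gamma$ on $[1,\infty)$ such that

$$\delta\le t\gamma'(t)/\gamma(t)\le1/\delta$$

for some $\delta>0$. All positive powers are regular. We call $\gamma$ *diffusive* if in addition $K=\sup_t\gamma(t)^2/t<\infty$. We put $\gamma_j=\gamma(2^j)$ and $\mathcal F_n=\sigma(\xi_1,\dots,\xi_n)$. The integral of a scalar or vector function $f$ against a measure $Q$ is written $Q(f)$. The notation $g\approx h$ means that $g/h$ is bounded away from $0$ and $\infty$. Constants $C$ may depend on the walk, the norming, the weight and the test function, but never on a time or a block index.

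**2. Occupation sums of random walks.** Fix a walk and a regular norming $\gamma$. Define

$$V(t,r)=\sum_{0\le n\le t}P(|S_n|\le r),\qquad v(t)=V(t,\gamma(t)).$$

LEMMA 2.1. *There is a constant $C_d$, depending only on $d$, such that for all $t,r>0$, $a,R\ge1$ and $y\in\mathbb R^d$,*

$$\sum_{0\le n\le at}P(|S_n-y|\le Rr)\le C_d\,aR^d\,V(t,r).\tag{2.1}$$

PROOF. Cover $[0,at]\times\{x:|x-y|\le Rr\}$ by at most $C_daR^d$ sets $I\times D$, where $I$ is an interval of length $t$ and $D$ is a ball of diameter $r$. By the strong Markov property at the first visit, the expected number of visits of $(n,S_n)$ to one such set is at most $V(t,r)$. □

Thus $v$ is nondecreasing, $1\le v(t)\le2t$, and $v(2t)\le Cv(t)$. A *weight* is a positive $C^1$ function $w$ on $[1,\infty)$ satisfying

$$|tw'(t)|\le Cw(t),\qquad w(t)\le C/v(t).$$

The function $1/t$ is always a weight. There is also always a weight with $w\approx1/v$, namely

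$$w(t)=1/U(t),\qquad U(t)=\sum_{n\ge0}E\exp\{-n/t-|S_n|^2/\gamma(t)^2\}.\tag{2.2}$$

Indeed $U\ge e^{-2}v$, while (2.1) gives

$$U(t)+t|U'(t)|\le C\sum_{n\ge0}E\exp\{-\tfrac12(n/t+|S_n|^2/\gamma(t)^2)\}\le C\sum_{m\ge1}e^{-m/2}V(mt,\sqrt m\,\gamma(t))\le Cv(t).$$

Fix any weight $w$. Choose a smooth function $\chi\ge0$ with compact support in $(1/2,2)$ such that $\sum_{j\in\mathbb Z}\chi(2^{-j}t)=1$ for $t>0$. For $j\ge1$ let $w_j(t)=\chi(2^{-j}t)w(t)$, taken to be $0$ outside $(2^{j-1},2^{j+1})$. Define

$$G_j(f)=\sum_nw_j(n)f(S_n/\gamma(n)),\qquad q_j(f)=EG_j(f),\qquad Q_J=\sum_{j=1}^Jq_j.$$

The $q_j$ and $Q_J$ are finite measures on $\mathbb R^d$. If $f\ge0$ and $2^J\le N<2^{J+1}$, then

$$\sum_{j\le J-1}G_j(f)\le\sum_{2\le n\le N}w(n)f(S_n/\gamma(n))\le\sum_{j\le J+1}G_j(f).\tag{2.3}$$

LEMMA 2.2. *If $f$ is a bounded Borel function with compact support, then*

$$q_j(|f|)\le C,\qquad EG_j(|f|)^2\le Cq_j(|f|).$$

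PROOF. The function $w_j(t)|f(x/\gamma(t))|$ is at most $C/v(2^j)$. It vanishes unless $t\le2^{j+1}$ and $|x|\le C\gamma_j$. So, by (2.1), the terms of $G_j(|f|)$ with index at least $n$ have a sum whose conditional expectation given $\mathcal F_n$ is at most $C$. Taking $n=0$ gives the first bound. For the second, expand the square and condition on the earlier of the two times. □

LEMMA 2.3. *Let $\Gamma$ be a bounded function of $(S_n)_{n\ge m}$, where $m\ge1$. Put $M_n=E[\Gamma\mid\mathcal F_n]-E\Gamma$, write $M_1=e(\xi_1)$, and let $\Delta_n=M_n-\sum_{i\le n}e(\xi_i)$. Then $\Delta_n$ is a martingale and, for $n\le m$,*

$$EM_n^2\le\frac nm\,E\Gamma^2,\qquad E\Delta_n^2\le\Big(\frac nm\Big)^2E\Gamma^2.\tag{2.4}$$

PROOF. The martingale property holds because $Ee(\xi)=0$. The variable $M_m$ is a centered symmetric function of $\xi_1,\dots,\xi_m$. Its Hoeffding components

$$Z_I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}E[M_m\mid\xi_i,\ i\in I'],\qquad\varnothing\ne I\subset\{1,\dots,m\},$$

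are orthogonal, and $M_n$ is the sum of those with $I\subset\{1,\dots,n\}$. By symmetry, $Z_{\{i\}}=e(\xi_i)$ and $EZ_I^2=\sigma_{|I|}^2$ depends only on $|I|$. Therefore

$$EM_n^2=\sum_{r\ge1}\binom nr\sigma_r^2,\qquad E\Delta_n^2=\sum_{r\ge2}\binom nr\sigma_r^2.$$

Now use $\binom nr\le(n/m)^r\binom mr$ and $EM_m^2\le E\Gamma^2$. □

LEMMA 2.4. *Let $f\ge0$ be a bounded Borel function with compact support. If $Q_J(f)\to\infty$, then*

$$\lim_{N\to\infty}\frac{\sum_{n\le N}w(n)f(S_n/\gamma(n))}{\sum_{n\le N}w(n)Ef(S_n/\gamma(n))}=1\quad\text{a.s.}$$

*In particular, $f(S_n/\gamma(n))>0$ infinitely often a.s.*

PROOF. The variable $G_j=G_j(f)$ is $\mathcal F_{2^{j+1}}$-measurable, and $G_k$ is a function of $(S_n)_{n\ge2^{k-1}}$. For $j\le k-2$, Lemma 2.2 and the first bound in (2.4) give

$$|\operatorname{Cov}(G_j,G_k)|\le C2^{-(k-j)/2}\sqrt{q_j(f)q_k(f)}.$$

For $j=k-1$ and $j=k$ the same bound follows from the Cauchy–Schwarz inequality. Summing, we get $\operatorname{Var}\sum_{j\le J}G_j\le CQ_J(f)$.

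Let $J_i$ be the first $J$ with $Q_J(f)\ge i^2$. By Lemma 2.2, $Q_{J_i}(f)=i^2+O(1)$. Chebyshev's inequality and the Borel–Cantelli lemma show that $\sum_{j\le J}G_j/Q_J(f)\to1$ a.s. along $J_i$. By monotonicity this holds along all $J$. The lemma follows from (2.3) and $q_j(f)\le C$. □

**3. The projection method.** In this section the walk is full and $\gamma$ is diffusive. The inner product and norm of $L^2(\mu)$ are denoted by $(\cdot,\cdot)_\mu$ and $\|\cdot\|_\mu$.

Fix $f\in C_c^\infty(\mathbb R^d)$. For $j\ge1$, real $s\ge0$ and $y\in\mathbb R^d$ define

$$\Phi_j(t,x)=\gamma(t)w_j(t)f(x/\gamma(t)),\qquad\Gamma_j=\sum_n\Phi_j(n,S_n),$$

$$\phi_j(s,y)=\sum_{n\ge0}E\Phi_j(s+n,y+S_n),\qquad e_j(y)=\phi_j(1,y)-\phi_j(0,0).$$

Here $\Phi_j(t,\cdot)=0$ for $t\notin(2^{j-1},2^{j+1})$, so all the sums are finite. For integers $n\le2^{j-1}$ we have $E[\Gamma_j\mid\mathcal F_n]=\phi_j(n,S_n)$. Thus $e_j$ is the function $e$ of Lemma 2.3 for $\Gamma=\Gamma_j$ and $m=2^{j-1}$. It is bounded and has mean zero under $\mu$.

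We need two descriptions of $e_j$. The first comes from Taylor's formula. By the assumptions on $\gamma$ and $w$,

$$|\partial_t\Phi_j|\le\frac{C\gamma_j2^{-j}}{v(2^j)},\qquad|\nabla_x^2\Phi_j|\le\frac{C}{\gamma_jv(2^j)},$$

and both derivatives vanish unless $t\le2^{j+1}$ and $|x|\le C\gamma_j$. Lemma 2.1 gives $|\partial_s\phi_j|\le C\gamma_j2^{-j}$ and $|\nabla_y^2\phi_j|\le C/\gamma_j$ everywhere. Since $\nabla_y\phi_j(0,0)=q_j(\nabla f)$, it follows that

$$\big|\phi_j(s,y)-\phi_j(0,0)-\langle y,q_j(\nabla f)\rangle\big|\le C\big(s\gamma_j2^{-j}+|y|^2/\gamma_j\big).\tag{3.1}$$

The second description comes from the symmetry of $S_n$ in the steps. If $\psi\in L^2(\mu)$ has mean zero, then

$$(\psi,e_j)_\mu=E[\psi(\xi_1)\Gamma_j]=\sum_{n\ge1}\frac1nE\Big[\Phi_j(n,S_n)\sum_{i\le n}\psi(\xi_i)\Big].\tag{3.2}$$

Lemmas 2.2 and 2.3 bound $\|e_j\|_\mu$ by $C\sqrt{q_j(|f|)}$. The sum of these square roots is too large for our purpose when returns are rare. The next lemma removes the square roots.

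LEMMA 3.1. *For all $J$,*

$$\Big\|\sum_{j\le J}e_j\Big\|_\mu\le C\big(1+Q_J(|f|+|\nabla f|)\big).\tag{3.3}$$

PROOF. Write $a_j=q_j(|f|)$. We claim that for $j\le k$,

$$|(e_j,e_k)_\mu|\le Ca_j\,q_k(|\nabla f|)+C2^{-\delta(k-j)}(a_j+a_k).\tag{3.4}$$

By Lemma 2.2, $E\Gamma_k^2\le C\gamma_k^2a_k$. The first bound in (2.4) with $n=1$ gives $\|e_k\|_\mu^2\le C\gamma_k^22^{-k}a_k\le Ca_k$. This proves (3.4) when $k-j\le1$.

Let $j\le k-2$ and $N=2^{j+1}$, so that $N\le2^{k-1}$. Let $\Delta_n$ be the martingale of Lemma 2.3 for $\Gamma_k$. For $n\le N$,

$$\sum_{i\le n}e_k(\xi_i)=\phi_k(n,S_n)-\phi_k(0,0)-\Delta_n.$$

Insert this in (3.2) with $\psi=e_k$. The martingale property allows us to replace $\Delta_n$ by $\Delta_N$, so $(e_j,e_k)_\mu=I_1-I_2$, where

$$I_1=\sum_n\frac1nE\big[\Phi_j(n,S_n)\big(\phi_k(n,S_n)-\phi_k(0,0)\big)\big],\qquad I_2=E\Big[\Delta_N\sum_n\frac1n\Phi_j(n,S_n)\Big].$$

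We use the bounds

$$\sum_n\frac1n|\Phi_j(n,S_n)|\le C\gamma_j2^{-j}G_j(|f|),\qquad\gamma_j\gamma_k2^{-k}\le K\,\frac{\gamma_j}{\gamma_k},\qquad\frac{\gamma_j}{\gamma_k}\le2^{-\delta(k-j)}.$$

If $\Phi_j(n,S_n)\ne0$, then $n\le N$ and $|S_n|\le C\gamma_j$. Hence (3.1), applied to $\phi_k$, yields

$$|I_1|\le C\gamma_j2^{-j}a_j\Big(\gamma_j\,q_k(|\nabla f|)+2^{j-k}\gamma_k+\frac{\gamma_j^2}{\gamma_k}\Big)\le Ca_j\big(q_k(|\nabla f|)+2^{-\delta(k-j)}\big).$$

By the Cauchy–Schwarz inequality, the second bound in (2.4) and Lemma 2.2,

$$|I_2|\le C\,2^{j-k}\gamma_k\sqrt{a_k}\cdot\gamma_j2^{-j}\sqrt{a_j}\le C2^{-\delta(k-j)}\sqrt{a_ja_k}.$$

This proves (3.4). Summing over $j\le k\le J$ gives

$$\Big\|\sum_{j\le J}e_j\Big\|_\mu^2\le CQ_J(|f|)\,Q_J(|\nabla f|)+CQ_J(|f|),$$

which implies (3.3). □

Let $\widetilde Q_J$ be the measure defined like $Q_J$, with $w_j(n)$ replaced by $w_j(n)\gamma(n)^2/n$. Then $\widetilde Q_J\le KQ_J$, and $\widetilde Q_J=Q_J$ when $\gamma(t)=\sqrt t$. We write $fAx$ for the vector function $x\mapsto f(x)Ax$, with $A$ as in (1.3).

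PROPOSITION 3.2. *Suppose that $Q_J(B)\to\infty$ for some bounded Borel set $B$. Then for every $f\in C_c^\infty(\mathbb R^d)$ and $\varepsilon>0$ there is a constant $C_\varepsilon$ such that for all $J$,*

$$\big|Q_J(\nabla f)-\widetilde Q_J(fAx)\big|\le\varepsilon\,Q_J(|f|+|\nabla f|)+C_\varepsilon.\tag{3.5}$$

PROOF. Fix a coordinate vector $\theta$. For large $R$ put

$$\psi_R(x)=\langle\Sigma_R^{-1}\theta,x\rangle1(|x|\le R),\qquad\psi(x)=\langle A\theta,x\rangle.$$

Then $E[\psi_R(\xi)\xi]=\theta$. For $R\le R'$ it follows that $(\psi_R,\psi_{R'})_\mu=\langle\Sigma_{R'}^{-1}\theta,\theta\rangle$, and so

$$\|\psi_R-\psi_{R'}\|_\mu^2=\langle(\Sigma_R^{-1}-\Sigma_{R'}^{-1})\theta,\theta\rangle.$$

Thus $\psi_R$ is Cauchy in $L^2(\mu)$. Since $\psi_R\to\psi$ pointwise, we have $\psi\in L^2(\mu)$ and $\|\psi_R-\psi\|_\mu\to0$.

By Lemma 2.4, $S_n/\gamma(n)\in B$ infinitely often a.s. Along these times $\psi(S_n)/n\to0$. The strong law of large numbers therefore forces $E\psi(\xi)=0$. Now (3.2) applies, and the linearity of $\psi$ gives

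$$\Big(\psi,\sum_{j\le J}e_j\Big)_\mu=\sum_{j\le J}\sum_n\frac1nE[\Phi_j(n,S_n)\langle A\theta,S_n\rangle]=\big\langle\theta,\widetilde Q_J(fAx)\big\rangle.$$

On the other hand, (3.1) with $s=1$ and $|y|\le R$ gives

$$\big|(\psi_R,e_j)_\mu-\langle\theta,q_j(\nabla f)\rangle\big|\le C_R/\gamma_j,$$

and $\sum_j1/\gamma_j<\infty$. Consequently

$$\big|\big\langle\theta,Q_J(\nabla f)-\widetilde Q_J(fAx)\big\rangle\big|\le\|\psi_R-\psi\|_\mu\,\Big\|\sum_{j\le J}e_j\Big\|_\mu+C_R'.$$

The constant in (3.3) does not depend on $R$. Choosing $R$ large and summing over the $d$ coordinate vectors proves (3.5). □

So far nothing prevents the mass of $Q_J$ from growing much faster on one ball than on another. The error in (3.5) involves only $f$ and its gradient, and this lets us exclude that possibility.

LEMMA 3.3. *Under the assumption of Proposition 3.2, for every $b\in\mathbb R^d$ and $0<\rho<R$ there is $C$ such that for all $J$,*

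$$Q_J(\{|x-b|\le R\})\le C\big(1+Q_J(\{|x-b|<\rho\})\big).\tag{3.6}$$

PROOF. Write $r=|x-b|$. Put $c_0=K\|A\|(R+1)(|b|+R+1)$ and $p=2(d+c_0)$. Choose a smooth function $h\ge0$ on $[0,\infty)$ which is constant near $0$ and equals $r^{-p}h_0(r)$ for $r\ge\rho$. Here $h_0$ is smooth and nonincreasing, equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$. Then

$$-rh'(r)\ge p\,h(r),\qquad r\ge\rho.\tag{3.7}$$

Let $f_i(x)=(x_i-b_i)h(r)$ and $H=\sum_i(|f_i|+|\nabla f_i|)$. We have

$$\sum_i\partial_if_i=dh+rh',\qquad K\Big|\sum_if_i(x)(Ax)_i\Big|\le c_0h.$$

Take the $i$th coordinate of (3.5) for $f_i$ and sum over $i$. This gives

$$Q_J\big(-rh'-(d+c_0)h-\varepsilon H\big)\le C_\varepsilon.\tag{3.8}$$

For $r\ge\rho$, (3.7) shows that $(d+c_0)h\le r|h'|/2$ and $H\le d(R+3)\,r|h'|$. Choose $\varepsilon=1/(4d(R+3))$. The integrand in (3.8) is then at least $r|h'|/4$ for $r\ge\rho$. In particular it is nonnegative for $r>R$ and at least $pR^{-p}/4$ for $\rho\le r\le R$. It is bounded for $r<\rho$, and (3.6) follows. □

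THEOREM 3.4. *Let $S_n$ be any full random walk in $\mathbb R^d$, let $\gamma$ be a diffusive norming and let $w$ be a weight. Put $L_N=\sum_{n\le N}w(n)P(|S_n|\le\gamma(n))$.*

(i) *If $L_\infty<\infty$, then $\sum_nw(n)P(|S_n|\le R\gamma(n))<\infty$ for every $R$.*

(ii) *If $L_\infty=\infty$, then $\mathcal L(\gamma)=\mathbb R^d$ a.s.*

(iii) *If $L_\infty=\infty$ and $\gamma(t)^2/t\to\kappa\in[0,\infty)$, then with probability $1$, for all $f\in C_c(\mathbb R^d)$,*

$$\lim_{N\to\infty}\frac1{L_N}\sum_{n\le N}w(n)f\Big(\frac{S_n}{\gamma(n)}\Big)=\pi(f):=\frac{\int f(x)e^{-\kappa\langle Ax,x\rangle/2}dx}{\int_{|x|\le1}e^{-\kappa\langle Ax,x\rangle/2}dx}.\tag{3.9}$$

PROOF. By Lemma 3.3, if $Q_J(B)\to\infty$ for one ball $B$, then the same is true for every ball. In view of (2.3) this proves (i). If $L_\infty=\infty$, Lemma 2.4 then shows that a.s. $S_n/\gamma(n)$ visits every ball with rational center and radius infinitely often. This proves (ii).

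For (iii), let $\ell_J=Q_J(\{|x|\le1\})$, so that $\ell_J\to\infty$. By Lemma 3.3 the measures $Q_J/\ell_J$ are eventually bounded on each compact set. Let $\pi'$ be a vague subsequential limit. Since $\gamma(t)^2/t\to\kappa$, we have $\widetilde Q_J(g)-\kappa Q_J(g)=o(\ell_J)$ for $g\in C_c(\mathbb R^d)$. Divide (3.5) by $\ell_J$, pass to the limit along the subsequence, and then let $\varepsilon\to0$. We obtain

$$\pi'(\nabla f-\kappa fAx)=0,\qquad f\in C_c^\infty(\mathbb R^d).$$

Substituting $f=g\,e^{\kappa\langle Ax,x\rangle/2}$ shows that the measure $e^{\kappa\langle Ax,x\rangle/2}\pi'(dx)$ has zero distributional gradient. It is therefore a multiple of Lebesgue measure. In particular $\pi'$ does not charge the unit sphere, so it gives mass $1$ to the unit ball. Hence $\pi'=\pi$, and $Q_J/\ell_J\to\pi$ vaguely.

By (2.3) and Lemma 2.2, (3.9) holds with the random sum replaced by its expectation. Lemma 2.4 then gives (3.9) a.s. for each nonzero $f\ge0$ in $C_c(\mathbb R^d)$. A countable family of such functions determines vague convergence, so one null set serves for all $f$. □

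We can now prove Kesten's conjecture.

THEOREM 3.5. *Let $S_n$ be any full random walk in $\mathbb R^d$ and let $\gamma$ be any diffusive norming, for instance $\gamma(t)=\sqrt t$. Let $\Lambda$ be the series in (1.2). If $\Lambda<\infty$, then $|S_n|/\gamma(n)\to\infty$ a.s. If $\Lambda=\infty$, then a.s. every point of $\mathbb R^d$ is a limit point of $S_n/\gamma(n)$.*

PROOF. Use the weight (2.2), for which $L_\infty$ and $\Lambda$ are finite together. The divergent case is Theorem 3.4(ii).

Suppose that $\Lambda<\infty$ and fix $R$. Let $\tau_j$ be the first $n\in[2^j,2^{j+1})$ with $|S_n|\le R\gamma(n)$, and let $\tau_j=\infty$ if there is none. If $0\le i\le2^j$ and $|S_{\tau_j+i}-S_{\tau_j}|\le\gamma_j$, then $|S_{\tau_j+i}|\le(R+1)\gamma(\tau_j+i)$. The strong Markov property gives

$$P(\tau_j<\infty)\,v(2^j)\le\sum_{2^j\le n<2^{j+2}}P\big(|S_n|\le(R+1)\gamma(n)\big).$$

In this range $w(n)\approx1/v(2^j)$. By Theorem 3.4(i), $\sum_jP(\tau_j<\infty)<\infty$. The Borel–Cantelli lemma gives $\liminf|S_n|/\gamma(n)\ge R$ a.s., and $R$ is arbitrary. □

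Theorems 3.4 and 3.5 together give (1.4). As an illustration, let $d=2$ and let the coordinates of $S_n$ be independent, the first a simple random walk and the second a standard Cauchy walk. For $\gamma(t)=\sqrt t$ we have $P(|S_n|\le\sqrt n)\approx n^{-1/2}$ and $v(n)\approx\sqrt n\log n$ for large $n$. So $S_n/\sqrt n$ tends to infinity in probability, and yet $\Lambda=\infty$. Its returns are dense in the plane and have the profile $e^{-x_1^2/2}dx_1dx_2$.

THEOREM 3.6. *Let $X_t$ be a full Lévy process, and define $\Lambda$, $A$, $w$ and $L_N$ from the walk $S_n=X_n$. Then Theorem 3.5 holds for $X_t/\gamma(t)$ as $t\to\infty$. Theorem 3.4(iii) holds with the sum in (3.9) replaced by $\int_1^Nw(t)f(X_t/\gamma(t))\,dt$.*

PROOF. If $\Lambda=\infty$, integer times already supply all the limit points. Suppose that $\Lambda<\infty$. Fix $R$, take $T$ so large that $P(X_1^*\le\gamma(T))\ge1/2$, and let $\tau=\inf\{t\ge T:|X_t|<R\gamma(t)\}$. Looking at the first integer time after $\tau$, we find that

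$$P(\tau<\infty)\le2P\big(|S_n|\le(R+1)\gamma(n)\text{ for some }n\ge T\big).$$

The right side tends to $0$ as $T\to\infty$. Hence $|X_t|/\gamma(t)\to\infty$ a.s.

For the last assertion let $(\mathcal G_t)$ be the filtration of $X$ and put $Y_t(g)=w(t)g(X_t/\gamma(t))$. For nonnegative $g,h\in C_c(\mathbb R^d)$ write $g\prec h$ if $g<h$ on the support of $g$. As $s\to\infty$,

$$\frac{w(t)}{w(s)}\,Eh\Big(\frac{\gamma(s)z+X_{t-s}}{\gamma(t)}\Big)\to h(z),$$

uniformly for $t\in[s,s+1]$ and $z$ in a compact set. So $g\prec h$ implies $Y_s(g)\le E[Y_t(h)\mid\mathcal G_s]$ for all large $s$ and all $t\in[s,s+1]$. If $g\prec f\prec h$, it follows that for large $n$,

$$Y_n(g)\le E\Big[\int_n^{n+1}Y_t(f)\,dt\ \Big|\ \mathcal G_n\Big]\le E[Y_{n+1}(h)\mid\mathcal G_n].$$

We use the following form of the martingale strong law ([15], Chapter 12). If $0\le Z_n\le C$ and $Z_n$ is $\mathcal G_{n+1}$-measurable, then a.s.

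$$\sum_{n\le N}Z_n=(1+o(1))\sum_{n\le N}E[Z_n\mid\mathcal G_n]+O(1).$$

Apply it to $\int_n^{n+1}Y_t(f)\,dt$ and to $Y_{n+1}(h)$, and use (3.9) for $g$ and $h$. All limit points of $L_N^{-1}\int_1^NY_t(f)\,dt$ then lie between $\pi(g)$ and $\pi(h)$. Take $g=(f-\varepsilon)^+$ and $h=f+\varepsilon h_1$, where $0\le h_1\in C_c(\mathbb R^d)$ is positive on the support of $f$, and let $\varepsilon\to0$. □

**4. The lacunary method.** The condition $\gamma(t)=O(\sqrt t)$ cannot be relaxed at all. For powers the next theorem goes back to Kesten [10] and Erickson [6], and so does the idea of using steps of widely separated sizes.

THEOREM 4.1. *Let $\gamma$ be a regular norming with $\limsup_{t\to\infty}\gamma(t)^2/t=\infty$, and let $F\subset\mathbb R^d$ be closed, possibly empty. There are a full random walk and a full compound Poisson process for which $\mathcal L(\gamma)=F$ a.s.*

PROOF. If $F\ne\varnothing$, choose $b_k\in F$, $k\ge1$, so that each point of a countable dense subset of $F$ equals $b_k$ for all $k$ in some infinite arithmetic progression. If $F=\varnothing$, choose $b_k$ with $|b_k|\to\infty$. Fix a unit vector $u$ and put $n_0=10$.

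*The step distribution.* Every step has a level $k\ge0$. Suppose that levels $1,\dots,k-1$ have been defined, and let $s_k$ be $1$ plus their contribution to $E|\xi|^2$. By the assumption on $\gamma$ we can choose an integer $m_k\ge8k^4$ such that $n_k=m_kn_{k-1}$ satisfies

$$\gamma(n_k)^2\ge k^5s_kn_k.$$

Put $H_k=k\gamma(kn_k)+(|b_k|+1)\gamma(n_k)$. Level $k\ge1$ consists of three kinds of steps:

- a *forward* step $H_ku$, with probability $1/n_{k-1}$;
- a *return* step $-m_kH_ku+\gamma(n_k)b_k$, with probability $1/(kn_k)$;
- a *balancing* step, with probability $1/(k^3n_k)$, whose value makes the mean of level $k$ zero.

The levels above $k$ have total probability at most $4/n_k$. The mass left over, which is at least $3/5$, is spread equally over the coordinate vectors and their negatives. These steps form level $0$, and they make the walk full.

Let $\tau_k$ be the time of the first step of level at least $k$. These times are finite and increase to $\infty$. Let $\alpha_k(n)$ and $\beta_k(n)$ count the forward and the return steps of level $k$ up to time $n$. Let $Z_k(n)$ be the sum of the steps of level below $k$ up to time $n$. Each of the following statements fails with probability $O(k^{-2})$.

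(a) $\tau_{k+1}\le kn_k$, and no balancing step of level $k$ occurs by time $kn_k$. The two failure probabilities are at most $e^{-k}$ and $k^{-2}$.

(b) $\beta_k(\tau_{k+1})\le1$. Indeed, given that a step is either a return step of level $k$ or a step of higher level, it is the former with probability at most $1/k$.

(c) $|Z_k(n)|\le\gamma(n_k)/k$ for all $n\le kn_k$. By Kolmogorov's inequality the failure probability is at most $k^3n_ks_k/\gamma(n_k)^2$.

(d) $\alpha_k(n)=m_k$ only if $|n-n_k|\le n_k/k$. Since $\alpha_k(n)$ is nondecreasing and is binomial with mean $m_kn/n_k$, Chebyshev's inequality bounds the failure probability by $Ck^2/m_k$.

(e) No return step of level $k$ and no step of higher level occurs by time $2n_{k-1}$. The failure probability is at most $10/m_k$.

So a.s. (a)–(e) hold for all large $k$.

*There are no limit points outside $F$.* Let $k$ be large and $\tau_k\le n<\tau_{k+1}$. By (a), $n\le kn_k$ and

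$$S_n=Z_k(n)+\big(\alpha_k(n)-m_k\beta_k(n)\big)H_ku+\beta_k(n)\gamma(n_k)b_k,$$

where $\alpha_k(n)$ and $\beta_k(n)$ are not both zero. If $\alpha_k(n)\ne m_k\beta_k(n)$, then (b), (c) and the choice of $H_k$ give $|S_n|\ge k\gamma(n)$. Otherwise $\beta_k(n)=1$ and $\alpha_k(n)=m_k$. In that case (c), (d) and the regularity of $\gamma$ give

$$S_n/\gamma(n)=(1+O(1/k))\,(b_k+O(1/k)).\tag{4.1}$$

Every limit point of $S_n/\gamma(n)$ in $\mathbb R^d$ is therefore a limit point of $(b_k)$, and $\mathcal L(\gamma)\subset F$.

*Every point of $F$ is a limit point.* Let $E_k$ be the event that, among the steps with index in $(2n_{k-1},2n_k]$, none has level above $k$, exactly one is a return step of level $k$, and that one has index at most $n_k/2$. The events $E_k$ are independent, and

$$P(E_k)\ge\frac{n_k}4\cdot\frac1{kn_k}\,(1-5/n_k)^{2n_k}\ge\frac ck$$

for some $c>0$. Hence a.s. $E_k$ occurs for infinitely many $k$ in each of the chosen progressions. Take such a $k$ large, and let $n$ be the time of the $m_k$th forward step of level $k$. By (d), $n_k/2<n\le2n_k$. By (e) and the definition of $E_k$, $\tau_k\le n<\tau_{k+1}$ and $\beta_k(n)=1$. So (4.1) holds at this time. Thus the closed set $\mathcal L(\gamma)$ contains a dense subset of $F$.

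Finally let $N_t$ be an independent Poisson process of rate $1$. Since $\gamma(N_t)/\gamma(t)\to1$ a.s., the process $S_{N_t}$ has the same limit set as the walk. □

**5. Problem (1.1) for additive processes.** On the power scale of [12] and [16], the results above take the following form. It applies at a critical exponent as well as away from one.

COROLLARY 5.1. *Let $\eta\ge2$, and let $\Lambda$ be given by (1.2) with $S_n=X_n$ and $\gamma(t)=t^{1/\eta}$. Every Lévy process in $\mathbb R^d$ satisfies*

$$\liminf_{t\to\infty}t^{-1/\eta}|X_t|=\begin{cases}0,&\text{if }\Lambda=\infty,\\ \infty,&\text{if }\Lambda<\infty,\end{cases}\qquad\text{a.s.}$$

*For $0<\eta<2$, every value in $[0,\infty]$ is the a.s. value of this lower limit for some Lévy process.*

PROOF. The first statement is trivial if $X\equiv0$. Otherwise apply Theorem 3.6 in the linear span of the support of $X_1$. For the second statement apply Theorem 4.1 with $F$ a single point or the empty set. □

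The results pass at once to the additive processes $X_{u(t)}$, normalized by $\gamma(u(t))$, where $X$ is a Lévy process and the clock $u$ is continuous, nondecreasing and unbounded with $u(0)=0$. They do not pass to all additive processes, even when a Brownian component is present. Let $W$ be a linear Brownian motion and put

$$X_t=W_t-\sqrt t\,\varphi(t),\qquad\varphi(t)=\sqrt{2\log\log(t+e)}.$$

Kolmogorov's test [9] states that, for a positive nondecreasing function $g$, the inequality $W_t>\sqrt t\,g(t)$ holds for arbitrarily large $t$ with probability $0$ or $1$ according as $\int^\infty g(t)e^{-g(t)^2/2}\,dt/t$ converges or diverges. The integral diverges for $g=\varphi$ and converges for $g=\varphi+\varepsilon$ when $\varepsilon>0$. Hence $\limsup X_t/\sqrt t=0$ a.s. The lower limit is $-\infty$, so by continuity the limit set of $X_t/\sqrt t$ is exactly $(-\infty,0]$.

Thus the half-line left open in [10] does occur among additive processes, and smoothing by a Gaussian component cannot exclude it. It is excluded by stationarity, which enters through (2.4), (3.1) and (3.2).

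The alternative is also special to large time. As $t\to0$, Bertoin, Doney and Maller [2] found Lévy processes for which $\limsup|X_t|/\sqrt t$ is finite and positive. For these the small-time limit set is nonempty and bounded.
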